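\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,textwidth=16cm,textheight=22cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lie}{\mathfrak}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\git}{/\!\!/}

\begin{document}

\title[Stabilizers and saturation]{Tensor products for simply-laced Lie algebras: stabilizers and saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
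The saturation conjecture of Kapovich and Millson predicts that $1$ is a
saturation factor for tensor products over every simply-laced Lie algebra.
In types $E_6$, $E_7$, $E_8$, the known saturation factors are the multiples
of $36$, $144$, $3600$. We prove that every sufficiently large integer is a
saturation factor, with explicit thresholds $360$, $1344$, $13440$. No
regularity condition is placed on the weights. We also prove the conjecture
for all triples whose stretched multiplicities are bounded. These results come
from a structure theorem: in a simply-laced adjoint group, a generic triple of
Hermitian elements with prescribed spectra and sum zero has connected
centralizer.
\end{abstract}

\maketitle

\section{Introduction}

Let $\lie g$ be a finite-dimensional simple Lie algebra over $\CC$, with root
lattice $Q$, and let $V(\lambda)$ be its irreducible module of highest weight
$\lambda$. For a triple $L=(\lambda,\mu,\nu)$ of dominant integral weights, put
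\[
 c(L):=\dim\bigl(V(\lambda)\otimes V(\mu)\otimes V(\nu)\bigr)^{\lie g}.
\]
The PRV conjecture, proved by Kumar \cite{Kum1} and Mathieu \cite{Mat},
supplies a family of triples with $c(L)\neq0$. It is the origin of the
Kostant--Kumar modules studied by Gupta, Raghavan and Viswanath \cite{GRV}.
Behind it lies the problem of finding \emph{all} such triples. These belong to
\[
 \cC:=\{L:\ \lambda+\mu+\nu\in Q\ \text{ and }\ c(nL)\ne0\text{ for some }n\geq1\},
\]
which is the set of lattice points of a rational polyhedral cone with known
inequalities \cite{BS,BK1}. A positive integer $N$ is a \emph{saturation
factor} if $c(NL)\neq0$ for all $L\in\cC$. Kapovich and Millson \cite{KM1,KM2}
conjectured that $1$ is a saturation factor when $\lie g$ is simply-laced.

In type $A$ this is the theorem of Knutson and Tao \cite{KT}. In type $D$ it was
verified in small rank \cite{KKM,Kie}, and a proof in all ranks is given in the
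recent preprint \cite{OAI}. For any $\lie g$, Kapovich and Millson \cite{KM2}
showed that $e^2$ is a saturation factor, where $e$ is the least common multiple
of the coefficients of the highest root. In types $E_6$, $E_7$, $E_8$ we have
$e=6,12,60$. To our knowledge no saturation factor prime to $e$ has been
published in these types, so it remained possible that $c(NL)=0$ for some
$L\in\cC$ and all odd $N$. This does happen in type $B$.

Our results are as follows; $\lie g$ is simply-laced throughout.

\medskip
\noindent\textbf{I. Saturation factors.}
Every large integer is a saturation factor (Theorem~\ref{thm:sat}). Explicitly,
\[
 c(NL)\neq0\quad\text{for all }L\in\cC\text{ and all }\quad
 N\geq\begin{cases}360&\text{in type }E_6,\\ 1344&\text{in type }E_7,\\
 13440&\text{in type }E_8.\end{cases}
\]
Moreover $c(NL)\sim vN^{d_L}$ as $N\to\infty$, with a constant $v>0$ that does
not depend on the residue class of $N$. If $c(NL)$ is bounded in $N$, then
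$c(L)=1$, so the conjecture holds for $L$. The weights may be arbitrarily
singular. We do not prove the full conjecture: for $d_L>0$, our argument leaves
the value $N=1$ open.

\medskip
\noindent\textbf{II. Principal stabilizers.}
A triple $L\in\cC$ gives solutions of $A_1+A_2+A_3=0$ in Hermitian elements of
$\lie g$ conjugate to $\lambda,\mu,\nu$. The component group of the centralizer
of a generic solution is the only possible obstruction to $c(NL)\neq0$ for large
$N$. We show that it is trivial in the adjoint group (Theorem~\ref{thm:conn}).
In type $A$ this reflects the connectedness of the automorphism group of a
quiver representation. In the other types special solutions can have
disconnected centralizer, so genericity is essential.

The proof reduces to an element $s$ of prime order with semisimple centralizer.
If $s$ fixed the generic solution, the centralizers of the three $A_i$ would
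have to be large in the nontrivial eigenspaces of $s$ and small in the trivial
one. A trace estimate leaves only a short list of possibilities. We exclude them using
Crawley-Boevey's solution of the additive Deligne--Simpson problem \cite{CB},
Schubert calculus on the spinor variety, and the PRV theorem. The results of
\cite{KT,KM2,OAI} are not used.

\medskip
\noindent\textbf{Organization of the paper:}
Section~\ref{sec:prelims} collects the tools. Section~\ref{sec:main} states the
two theorems and derives Part~I from Part~II. The proof of Part~II is reduced to
the exceptional types in Section~\ref{sec:red} and completed in
Section~\ref{sec:exc}. No computer calculation is involved.

\section{Preliminaries}\label{sec:prelims}

\subsection{}
In this subsection and the next, a \emph{module} is a finite-dimensional
Hermitian space $U$ with Hermitian operators $A_1,A_2,A_3$ of sum zero. Modules
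are completely reducible and admit the usual tensor operations. Let
$U_i^{\geq a}$ be the sum of the eigenspaces of $A_i$ with eigenvalue at least
$a$, and let $z_i(U):=\dim\ker A_i$. Define $\cH^0(U)$ and $\cH^1(U)$, of
dimensions $h^0(U)$ and $h^1(U)$, by the exact sequence
\[
 0\to\cH^0(U)\to U\to\bigoplus_{i=1}^3U/U_i^{\geq0}\to\cH^1(U)\to0 .
\]
Put $[U]:=z_1(U)+z_2(U)+z_3(U)-\dim U$. The second part of the next lemma is the
additive form of Scott's inequality \cite{Sco}.

\begin{lemma}\label{lem:scott}
\begin{enumerate}
\item If $0\neq u\in\bigcap_iU_i^{\geq a_i}$, then $a_1+a_2+a_3\leq0$, and
equality forces $A_iu=a_iu$ for all $i$. In particular
$\cH^0(U)=\bigcap_i\ker A_i$.
\item $[U]=2h^0(U)-h^1(U)-h^1(U^*)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), add the inequalities $\langle A_iu,u\rangle\geq a_i\|u\|^2$. By (1),
$h^0(U)=h^0(U^*)$. Now (2) follows by counting dimensions in the exact sequences
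for $U$ and $U^*$.
\end{proof}

\subsection{}
The \emph{type} of a module $V$ records the multiplicity $m_i(a)$ of each
eigenvalue $a$ of each $A_i$. We regard types as dimension vectors of a
star-shaped quiver with three arms. Its Cartan form is
\[
 (V,V')=\sum_{i,a}m_i(a)m'_i(a)-\dim V\dim V'=[V^*\otimes V'].
\]
A type has \emph{trace zero} if $\sum_{i,a}a\,m_i(a)=0$. If the spectrum of each
$A_i$ is symmetric about $0$, then
\begin{equation}\label{eq:selfdual}
 (V,V)=[V\otimes V]=2[\Lambda^2V]+[V].
\end{equation}

\begin{theorem}[Crawley-Boevey \cite{CB}]
Put $p(E):=1-\frac12(E,E)$. The type of an irreducible module $V$ is a root, and
$p(V)>\sum_kp(E_k)$ whenever it is a sum of two or more positive roots $E_k$ of
trace zero.
\end{theorem}

\begin{corollary}\label{cor:cb}
Let $V$ be irreducible.
\begin{enumerate}
\item If $(V,V)=0$, then the $m_i(a)$ have no common divisor $k>1$.
\item If $(V,V)=2$, then the type of $V$ is not a sum of two types of trace
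zero, each with multiplicities $(2,2)$, $(2,1,1)$, $(1,1,1,1)$ in some order.
\end{enumerate}
\end{corollary}
\begin{proof}
An isotropic root is conjugate to a multiple of the null root of an affine
subdiagram \cite[\S5.7]{Kac}. Hence in (1) the type $V/k$ would be a root, with
$p(V)=p(V/k)=1$. In (2) the summands would be real roots, and $p(V)=0$.
\end{proof}

\subsection{}
Let $G$ be a connected reductive group with maximal compact subgroup $K$. A
\emph{triple} is a collection $A_1,A_2,A_3\in\sqrt{-1}\,\lie k$ with sum zero.
It makes every representation of $G$ a module. Let $H\subset G$ be its
centralizer, which is the complexification of $H\cap K$. Let $\lie l_i$ be the
centralizer of $A_i$ in $\lie g$, and $P_i$ the parabolic subgroup with Lie
algebra $\lie g_i^{\geq0}$. Then $H$ is the stabilizer of the base point $x$ of
\[
 X:=G/P_1\times G/P_2\times G/P_3,
\]
and $\cN:=\cH^1(\lie g)$ is the normal space to the orbit $Gx$. Write
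$\cN=\cN^H\oplus\cN'$ as an $H$-module.

\begin{defn}
The triple is \emph{principal} if $\CC[\cN']^H=\CC$.
\end{defn}

\begin{lemma}\label{lem:cent}
Let $\Gamma\subset H\cap K$ be a closed abelian subgroup. A principal triple for
$G$ is also principal for $G':=Z_G(\Gamma)^\circ$.
\end{lemma}
\begin{proof}
The normal space for $G'$ is $\cN^\Gamma=\cN^H\oplus\cN'^{\,\Gamma}$. The group
$H\cap G'$ has finite index in the normalizer of $\Gamma$ in $H$. By Luna's
theorem \cite{Lun2}, the map $\cN'^{\,\Gamma}\git(H\cap G')\to\cN'\git H$ is
therefore finite. Its target is a point, hence so is its source.
\end{proof}

\subsection{}
We number simple roots and fundamental weights $\Lambda_j$ as in Bourbaki. For a
weight $\gamma$, let $\overline\gamma$ be its dominant conjugate. The PRV theorem
\cite{Kum1,Mat} says that $V(\overline{\lambda+w\mu})$ occurs in
$V(\lambda)\otimes V(\mu)$ for every element $w$ of the Weyl group.

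\section{Principal stabilizers and saturation factors}\label{sec:main}

\subsection{}
We now state the two main results.

\begin{theorem}\label{thm:conn}
Let $G$ be a connected reductive group with simply-laced root system. The
centralizer of a principal triple satisfies $H=Z(G)H^\circ$. In particular it is
connected when $G$ is adjoint.
\end{theorem}

\begin{theorem}\label{thm:sat}
Let $\lie g$ be simple and simply-laced, and let $d$ be the number of non-simple
positive roots. For each $L\in\cC$ there are $v>0$ and an integer
$0\leq d_L\leq d$ such that:
\begin{enumerate}
\item $c(NL)\sim vN^{d_L}$ as $N\to\infty$ through all integers;
\item each residue class modulo $e$ contains at most $d_L$ integers $N\geq0$
with $c(NL)=0$;
\item $c(NL)\neq0$ for all $N\geq2ed_L$;
\item if $c(NL)$ is bounded in $N$, then $c(L)=1$.
\end{enumerate}
In particular, every integer $N\geq2ed$ is a saturation factor.
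\end{theorem}

In types $E_6$, $E_7$, $E_8$ we have $d=30,56,112$, which gives the thresholds in
the introduction.

\begin{rem}
Both theorems fail in type $B_n$ for $n\geq2$. Three generic isotropic lines in
$\CC^{2n+1}$ have stabilizer $O_{2n-2}$ in $SO_{2n+1}$, and
$c(N\Lambda_1,N\Lambda_1,N\Lambda_1)\neq0$ only for even $N$.
\end{rem}

The proof of Theorem~\ref{thm:conn} is given in Sections~\ref{sec:red} and
\ref{sec:exc}. Here we deduce Theorem~\ref{thm:sat} from it.

\subsection{}
Let $G$ be the adjoint group and $L=(\lambda,\mu,\nu)\in\cC$. Identify weights
with Hermitian elements by an invariant form. Let $\cL$ be the ample line bundle
of weight $L$ on the corresponding variety $X$. It is $G$-linearized because
$\lambda+\mu+\nu\in Q$, and $c(NL)=\dim H^0(X,\cL^N)^G$. Let
$\pi\colon X^{ss}\to Y$ be the GIT quotient.

By the Kempf--Ness theorem \cite[Ch.~8]{MFK}, the closed orbits in $X^{ss}$ are
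the orbits of the points attached to triples conjugate term by term to
$\lambda,\mu,\nu$. By Luna's slice theorem \cite{Lun1}, $Y$ is modelled on
$\cN\git H$ near such a point, and the triples over the open stratum of $Y$ are
principal. In all cases $H^\circ$ acts trivially on the fibre $\cL_x$, since some
power of $\cL$ has an invariant section not vanishing at $x$.

The next lemma uses the method of \cite{Kum2}.

\begin{lemma}
The bundle $\cL^e$ descends to an ample line bundle $\mathcal O(1)$ on $Y$.
\end{lemma}
\begin{proof}
By Kempf's descent lemma \cite[Thm.~2.3]{DN}, it suffices to show for every
triple that each $s\in H\cap K$ acts trivially on $\cL_x^e$. Put
$G'=Z_G(s)^\circ$, with root system $\Delta'$. Conjugate each $A_i$ within $G'$
into a fixed Cartan subalgebra, and let $\gamma\in Q$ be the sum of the three
resulting weights. Then $s$ acts on $\cL_x$ by $\gamma(s)^{-1}$. Since
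$\sum A_i=0$, the weight $\gamma$ vanishes on the centre of $\lie g'$, so it lies
in $\mathbb Q\Delta'$. A base of $\Delta'$ is conjugate to a proper subset of the
extended Dynkin diagram. Hence the order of the torsion subgroup of
$Q/\ZZ\Delta'$ divides one of the marks of that diagram. Thus
$e\gamma\in\ZZ\Delta'$ and $\gamma(s)^e=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sat}]
For $0\leq j<e$ let $\mathcal F_j:=(\pi_*\cL^j)^G$, a torsion-free coherent sheaf
on $Y$ of rank at most one. Take a principal triple. By Theorem~\ref{thm:conn},
$H$ is connected and so acts trivially on $\cL_x$. Thus $\cL^j$ has a nonzero
invariant section on $Gx$. This orbit is closed in an invariant affine open
subset $\pi^{-1}(Y')$, so the section extends invariantly to that subset. Hence
$\mathcal F_j$ has rank one.

For large $m$, the number $c((j+me)L)=\dim H^0(Y,\mathcal F_j(m))$ is a
polynomial in $m$ of degree $d_L:=\dim Y$, with leading coefficient independent
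of $j$. This proves (1).

By Berenstein and Zelevinsky \cite{BZ}, $c(NL)$ counts the lattice points in the
$N$th dilate of a rational polytope of dimension at most $d$. It is therefore a
quasi-polynomial for all $N\geq0$. So $d_L\leq d$, and on each residue class
modulo $e$ it agrees for all $N\geq0$ with the polynomial just found. This proves
(2). If $d_L=0$, these polynomials equal $1$, which proves (4).

The integers $N$ with $c(NL)\neq0$ are closed under addition. So if $c(NL)=0$ and
$k\in\{0,e,2e,\dots\}$ is at most $N$, then $c(kL)=0$ or $c((N-k)L)=0$. By (2)
there are at most $2d_L$ such $k$, whence $N<2ed_L$.
\end{proof}

\begin{corollary}
For each face $F$ of the cone spanned by $\cC$ there is $L_F\in\cC\cap F$ such
that $c(L_F+L)\neq0$ for all $L\in\cC\cap F$.
\end{corollary}
\begin{proof}
Take $2ed$ times the sum of a finite set of generators of the monoid $\cC\cap F$.
\end{proof}

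Thus any counterexamples to the saturation conjecture have density zero in every
face.

\section{Reduction to the exceptional types}\label{sec:red}

\subsection{}
Suppose that Theorem~\ref{thm:conn} fails, and take a counterexample with
$\dim G$ minimal. The statement depends only on the simple factors of the adjoint
group, so we may assume that $G$ is simple and adjoint. Choose an element
$s\in H\cap K$ of finite order outside $H^\circ$. Let
$\lie g=\bigoplus_j\lie g_j$ be the grading defined by $s$, and put
$G_0=Z_G(s)^\circ$. The triple lies in $\lie g_0$.

\begin{proposition}\label{prop:red}
\begin{enumerate}
\item $\lie g_0$ is semisimple and $\cH^0(\lie g_0)=0$.
\item $\cH^1(\lie g_j)=0$ for $j\neq0$.
\item The order of $s$ is a prime $p$.
\item If $Z_G(s)$ is connected, then $H$ is finite.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) If $H\cap G_0$ is infinite, it contains a nontrivial compact torus $\Gamma$.
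Then $M=Z_G(\Gamma)$ is a proper Levi subgroup containing $s$. By
Lemma~\ref{lem:cent} and minimality, $s\in Z(M)(H\cap M)^\circ$. But $Z(M)$ is
connected, since $G$ is adjoint, and it lies in $H$. This gives $s\in H^\circ$, a
contradiction. So $H\cap G_0$ is finite, and (1) follows.

(2) By (1), $s$ fixes no nonzero vector of $\operatorname{Lie}H$. A finite order
automorphism of a nonzero semisimple Lie algebra has nonzero fixed vectors, so
$S:=H^\circ$ is a torus. The only $s$-invariant character of $S$ is the trivial
one. If $\cN'\neq0$, take a nonzero linear form on $\cN'$ which is an
$S$-eigenvector. The product of its translates by the powers of $s$ is a
nonconstant $S$-invariant. As $H/S$ is finite, this contradicts
$\CC[\cN']^H=\CC$. So $H$ acts trivially on $\cN$, which gives (2).

(3) By (1), $s$ corresponds to a vertex of the fundamental alcove. Its order $m$
is the mark of that vertex, and $Z(G_0)=\langle s\rangle$ \cite[\S8.6]{Kac}.
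Suppose $m$ has a prime divisor $p<m$. Then $G'=Z_G(s^p)^\circ$ lies strictly
between $G_0$ and $G$. By Lemma~\ref{lem:cent} and minimality, $s=zh$ with
$z\in Z(G')$ and $h\in(H\cap G')^\circ\subset S$. Hence $s$ centralizes
$(H\cap G')^\circ$, which is then trivial by (1). So $s\in Z(G')$, contradicting
$G'\neq G_0$.

(4) By minimality and (1), $H\cap G_0=Z(G_0)=\langle s\rangle$. The fixed group
$S^s$ has order $p^{\dim S/(p-1)}$. If $Z_G(s)=G_0$ and $S\neq1$, then
$S^s=\langle s\rangle$, contradicting $s\notin S$.
\end{proof}

Lemma~\ref{lem:scott} now gives
\begin{equation}\label{eq:basic}
 \sum_iz_i(\lie g_0)\leq\dim\lie g_0,\qquad
 \sum_iz_i(\lie g_1)=\dim\lie g_1+2h^0(\lie g_1).
\end{equation}
We also note that
\begin{equation}\label{eq:noideal}
 \text{no }\lie l_i\text{ contains a simple ideal of }\lie g_0.
\end{equation}
Indeed, the projections of the triple to such an ideal would commute,
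contradicting $\cH^0(\lie g_0)=0$.

\subsection{}
In type $A$ all marks equal $1$, so no element $s$ as above exists. In type $D$
we have $\lie g_0=\Lambda^2V_1\oplus\Lambda^2V_2$ and $\lie g_1=V_1\otimes V_2$,
where $V_k$ is an orthogonal space of dimension at least $4$.

Each $V_k$ is the complexification of a real representation of the
$\sqrt{-1}A_i$. Since $\cH^0(\Lambda^2V_k)=0$, its real irreducible summands are
absolutely irreducible, and at most one of them is trivial. So $V_k$ has an
irreducible orthogonal summand $U_k$ of dimension $u_k\geq3$. By
Lemma~\ref{lem:scott} and \eqref{eq:selfdual},
\[
 (U_k,U_k)=2[\Lambda^2U_k]+[U_k]\leq0,\qquad
 (U_1,U_2)=2h^0(U_1\otimes U_2)\geq0 .
\]
On the other hand, the Cartan form is a sum of squares on the virtual type
$u_2U_1-u_1U_2$, which has dimension zero. Hence
\[
 2u_1u_2(U_1,U_2)\leq u_2^2(U_1,U_1)+u_1^2(U_2,U_2),
\]
with equality only if the two types are proportional. It follows that they are
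proportional, that $h^0(U_1\otimes U_2)=0$, and that
$[\Lambda^2U_k]=[U_k]=0$. By Corollary~\ref{cor:cb}(1) the two types are equal.

Identify $U_1$ and $U_2$ with one orthogonal space $U$, and consider the variety
of triples of self-dual filtrations of this type. Since $h^1(\Lambda^2U_k)=0$,
each $U_k$ defines an open orbit in it. The $i$th factor of the variety is
connected if $z_i(U)>0$, and otherwise has two components exchanged by $O(U)$.
Now $\sum z_i(U)=\dim U$, and $z_i(U)<\dim U$ by irreducibility. So at most one
$z_i(U)$ vanishes, and $O(U)$ has only one open orbit. Thus $U_1$ and $U_2$ are
isomorphic as filtered spaces, contradicting $h^0(U_1\otimes U_2)=0$.

\section{The exceptional types}\label{sec:exc}

\subsection{}
Ten cases remain. In the table, $\tau=\dim\lie g_0-\dim\lie g_1$.
\[
\begin{array}{c|cc|ccc|ccccc}
\lie g&\multicolumn{2}{c|}{E_6}&\multicolumn{3}{c|}{E_7}&\multicolumn{5}{c}{E_8}\\ \hline
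\lie g_0&A_1A_5&3A_2&A_1D_6&A_7&A_2A_5&A_1E_7&D_8&A_2E_6&A_8&2A_4\\
p&2&3&2&2&3&2&2&3&3&5\\
\dim\lie g_1&40&27&64&70&45&112&128&81&84&50\\
\tau&-2&-3&5&-7&-2&24&-8&5&-4&-2
\end{array}
\]
Put $z_i:=z_i(\lie g_1)$ and $t_i:=z_i(\lie g_0)-z_i$. By \eqref{eq:basic},
\begin{equation}\label{eq:zt}
 z_1+z_2+z_3\geq\dim\lie g_1,\qquad t_1+t_2+t_3\leq\tau .
\end{equation}
The group $Z_G(s)$ is connected in type $E_8$. It is also connected for
$A_1D_6\subset E_7$, because the symmetry of the extended diagram moves the
corresponding node. In these cases $H$ is finite, and the first inequality in
\eqref{eq:zt} is an equality.

Each $\lie l_i$ is a proper Levi subalgebra of $\lie g$, on which $s$ acts as an
inner automorphism. Its fixed part $\lie l_{i,0}$ is a Levi subalgebra of
$\lie g_0$. We name Levi subalgebras by their semisimple types. For $p=2,3$, the
number $t_i$ is the trace of $s$ on $\lie l_i$, and $\dim\lie l_i=pz_i+t_i$. For
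$p=2$, we call the roots of $\lie g_1$ \emph{odd}.

\subsection{}\label{sec:traces}
The trace on $\lie l_i$ is the corank of $\lie l_i$ plus the traces on its simple
factors. The latter are read off from the classification of inner automorphisms
\cite[\S8.6]{Kac}.

For $p=2$, the trace on $A_n$ is $(a-b)^2-1$ with $a+b=n+1$. On the other simple
factors it is positive, with the following exceptions.
\[
\begin{array}{c|cccccc}
\text{factor}&D_4&D_5&D_6&D_7&E_6&E_7\\ \hline
\text{trace}&-4&-3&-6&-5&-2&-7\\
\text{fixed part}&4A_1&2A_1A_3&2A_3&A_3D_4&A_1A_5&A_7
\end{array}
\]
In every type the minimum is attained exactly when there is a base consisting of
odd roots.

For $p=3$, the trace on $A_n$ is at least $-1$, and is nonnegative unless
$3\mid n+1$. On $D_n$ it is nonnegative. On $E_6$ it is $-3$, with fixed part
$3A_2$, or at least $3$. On $E_7$ it is $-2$, with fixed part $A_2A_5$, or at
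least $7$.

Each factor $A_n$ with $p\mid n+1$ contributes one dimension to the radical of the
root lattice of $\lie l_i$ modulo $p$. So the number of such factors is at most
the corank of $\lie l_i$, except that it may be larger by one for
$(\lie g,p)=(E_7,2)$ or $(E_6,3)$. Inspecting subdiagrams, we obtain the complete
lists of negative traces in $E_7$ and $E_8$ for $p=2$:
{\small
\begin{equation}\label{eq:listE7}
\begin{array}{c|ccccccccccc}
E_7&D_6&D_5A_1&D_4A_1&E_6&D_5&A_5A_1&D_4&A_3A_2A_1&A_32A_1&A_23A_1&4A_1\\ \hline
t_i&-5&-3&-3&-1&-1&-1&-1&-1&-1&-1&-1\\
z_i&36&26&18&40&24&20&16&14&12&10&8
\end{array}
\end{equation}
\begin{equation}\label{eq:listE8}
\begin{array}{c|cccccccc}
E_8&E_7&D_7&D_6&E_6A_1&D_5A_2&D_5A_1&D_4A_2&D_4A_1\\ \hline
t_i&-6&-4&-4&-2&-2&-2&-2&-2\\
z_i&70&48&36&42&28&26&20&18
\end{array}
\end{equation}}%
Every subdiagram of $E_7$ of a type in \eqref{eq:listE7}, other than $E_6$, $D_5$
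and $D_4$, contains the nodes $2,5,7$. In those cases, therefore,
\begin{equation}\label{eq:three}
 \lie l_i\text{ has three orthogonal odd roots whose half-sum is a weight of }E_7 .
\end{equation}

The largest proper Levi subalgebras of $E_8$ are $E_7$, $D_7$, $E_6A_1$, $E_6$,
$D_6$, $A_7$, of dimensions $134$, $92$, $82$, $80$, $68$, $64$. The others have
dimension at most $54$, and none has dimension strictly between $40$ and $48$. One
combination will arise twice, so we dispose of it first.

\begin{lemma}\label{lem:D7D7A7}
In type $E_8$, the $\lie l_i$ are not of types $D_7$, $D_7$, $A_7$.
\end{lemma}
\begin{proof}
Otherwise $\dim X=78+78+92=\dim G$, and $Gx$ is open because $H$ is finite. This
orbit has finite Picard group and no nonconstant units. So its complement contains
exactly three prime divisors, and their classes in $\operatorname{Pic}X=\ZZ^3$ are
linearly independent. Write $(a,b,c)$ for the class of
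$(a\Lambda_1,b\Lambda_1,c\Lambda_2)$. A nonzero invariant effective divisor has
$a,b\geq1$.

By the PRV theorem there are invariant divisors of classes $(1,1,0)$ and
$(1,1,1)$. For the second, use $(2,0^7)+(0,1^4,0^3)=(2,1^4,0^3)$ in the standard
coordinates. Both divisors must be prime. Exchanging the first two factors of $X$
permutes the three prime divisors and fixes these two, so it fixes the third. All
three classes then have $a=b$, a contradiction.
\end{proof}

\subsection{Odd primes}
Let $p=5$. By Vinberg \cite{Vin}, a $\ZZ/5$-graded semisimple Lie algebra $\lie f$
has $\dim\lie f_1-\dim\lie f_0$ at most the dimension of a Cartan subspace, which
is at most $\frac14\operatorname{rank}\lie f$. Apply this to
$[\lie l_i,\lie l_i]$, of rank at most $7$. Since $\lie l_i$ has nonzero centre,
we get $t_i\geq0$, contradicting $\tau=-2$.

Now let $p=3$. In $E_6$ we have $t_i\geq-1$, with equality only for $2A_2A_1$,
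where $z_i=7$. So \eqref{eq:zt} forces $\sum z_i=21<27$, which is impossible. In
$E_7$ a negative trace requires $\lie l_{i,0}$ to be of type $3A_2$. Such a Levi
subalgebra of $A_2A_5$ violates \eqref{eq:noideal}.

In $E_8$ the negative traces are
\[
 (\lie l_i,t_i,z_i)=(E_6A_1,-2,28),\quad(E_6,-1,27),\quad(E_7,-1,45).
\]
Suppose $\lie g_0=A_8$. The traces cannot be $(-2,-1,-1)$, since then
$\sum z_i\neq84$. So two of the $\lie l_i$ have $(t_i,z_i)=(-2,28)$. The third has
$z_i=28$ and $t_i\leq0$, so its dimension is $82$ and it is of the same kind.
Hence each $A_i$ has multiplicities $(3,3,3)$ on the irreducible module $\CC^9$.
This contradicts Corollary~\ref{cor:cb}(1).

Suppose $\lie g_0=A_2E_6$. By \eqref{eq:noideal}, $\lie l_{i,0}$ contains no Levi
subalgebra of type $3A_2$ or $A_2A_5$. So $0\leq t_i\leq5$. Consequently no
$\lie l_i$ is of type $E_7$, and at most one is of type $E_6$ or $E_6A_1$, as
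these have $t_i\geq4$. Also $243\leq\sum\dim\lie l_i\leq248$. The only possibility
is $92+92+64$, which Lemma~\ref{lem:D7D7A7} excludes.

\subsection{Involutions with an ideal of type $A_1$}
Let $\alpha$ be the root of this ideal. By \eqref{eq:noideal}, $\alpha^\vee$
grades $\lie l_i$ in degrees $-1,0,1$, and the odd roots are those of degree
$\pm1$. Let $m_i=z_i/2$ be the dimension in degree $1$. On a simple factor this
dimension is $0$ or that of a cominuscule nilradical:
\[
 A_{a+b-1}\colon ab,\qquad D_n\colon 2n-2\text{ or }\tbinom n2,\qquad
 E_6\colon16,\qquad E_7\colon27 .
\]
The trace on a factor of type $D$ or $E$ is now at least $4$. So $t_i\geq0$ in
$E_6$ and $E_8$. This excludes $A_1A_5\subset E_6$, where $\tau=-2$.

For $A_1E_7\subset E_8$ we need $\sum m_i=56$. The value $m_i=27$ gives
$t_i=26>\tau$. Every other value is $21$, or is at most $17$ and different from
$14$. No three such numbers have sum $56$.

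For $A_1D_6\subset E_7$ we need $\sum m_i=32$ and $\sum t_i\leq5$. The half-sum in
\eqref{eq:three} would pair non-integrally with $\alpha^\vee$, so $t_i$ is not
negative. As $t_i$ is odd, $t_i\in\{1,3\}$. All factors of $\lie l_i$ are then of
type $A$, and either $m_i\leq9$, or $m_i=12$ and $\lie l_i$ is of type $A_6$.
Hence the $m_i$ are $12,12,8$. The third algebra has dimension $33$ or $35$, so it
is $A_4A_2$. The fixed parts are $A_2A_3$, $A_2A_3$, $A_22A_1$. As Levi
subalgebras of $\lie{so}_{12}$ these are $\lie{gl}_3\oplus\lie{so}_6$ (twice) and
$\lie{gl}_3\oplus\lie{gl}_1\oplus\lie{so}_4$. So $[\CC^{12}]=6+6+4-12=4$, and
$h^0(\CC^{12})\geq2$ by Lemma~\ref{lem:scott}. This gives a nonzero element of
$\cH^0(\Lambda^2\CC^{12})$, contradicting $\cH^0(\lie g_0)=0$.

\subsection{The case $A_7\subset E_7$}
Here $\lie g_0=\lie{sl}(V)$ with $V$ an irreducible module of dimension $8$, and
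$\lie g_1=\Lambda^4V$. An odd root of $\lie l_i$ is a set of four eigenvalues of
$A_i$ with sum zero. We have
\[
 \sum z_i\geq70,\qquad\sum\dim\lie l_{i,0}=\sum(z_i+t_i)\leq63,\qquad
 \dim\lie l_{i,0}\geq7 .
\]
In particular $D_6$ occurs at most once. Up to order, the traces are
$(-5,-3,\leq1)$, $(-5,-1,-1)$ or $(-3,-3,\leq-1)$. We consult \eqref{eq:listE7}.

If the first two algebras are $D_6$ and $D_5A_1$, then $z_3\geq8$ and
$\dim\lie l_{3,0}\leq9$. So $\lie l_3$ is $4A_1$, or $A_3$ has multiplicities
$(2,1^6)$ and $\lie l_3$ has a factor $A_2$. If they are $D_6$ and $D_4A_1$, then
$z_3\geq16$ and $\dim\lie l_{3,0}\leq17$. So $\lie l_3$ is $D_4$, $D_4A_1$ or
$A_4A_2$, with the minimal trace; note that $5A_1$ is not a Levi subalgebra of
$A_7$. For traces $(-5,-1,-1)$ we get $z_2+z_3=34$, so $\{z_2,z_3\}$ is
$\{24,10\}$ or $\{20,14\}$. Traces $(-3,-3,\leq-1)$ allow only
$(D_5A_1,D_5A_1,D_4A_1)$. We sort these possibilities into three groups.

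\smallskip
(i) \emph{Multiplicities $(4,4),(2^4),(2^4)$ or $(4,2,2),(4,2,2),(2^4)$.} Here
$(V,V)=0$, and Corollary~\ref{cor:cb}(1) gives a contradiction.

\smallskip
(ii) \emph{Multiplicities $(4,4),(4,2,2),(2,1^6)$ or $(4,4),(2^4),(3,2,2,1)$.}
Here $(V,V)=2$. The largest simple factors of the $\lie l_i$ are $D_6,D_5,A_2$ and
$D_6,D_4,A_4$ respectively. An odd root of such a factor splits the eigenvalues of
$A_i$ into two halves of sum zero. Both halves have multiplicities $(2,2)$ for
$D_6$, $(2,1,1)$ for $D_5$ and $A_4$, and $(1^4)$ for $D_4$ and $A_2$. This
contradicts Corollary~\ref{cor:cb}(2).

\smallskip
(iii) \emph{Types $(D_6,D_5A_1,4A_1)$ or $(D_6,A_5A_1,A_3A_2A_1)$.} Here
$\sum z_i=70$, so $h^0(\Lambda^4V)=0$ by \eqref{eq:basic}. Each $\lie l_i$
satisfies \eqref{eq:three}. Two of the three roots cut the eight eigenvalues into
four pairs. Integrality of the half-sum makes the third root their symmetric
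difference or its complement. Hence each pair has sum zero, and
\eqref{eq:selfdual} applies. In the first case $(V,V)=0$ and $[V]\leq4-8$. In the
second case $(V,V)=2$ and $[V]\leq0$. In both cases $[\Lambda^2V]>0$, so there is
a nonzero $\omega\in\cH^0(\Lambda^2V)$. It is nondegenerate because $V$ is
irreducible. Then $0\neq\omega\wedge\omega\in\cH^0(\Lambda^4V)$, a contradiction.

\subsection{The case $D_8\subset E_8$}
Here $\lie g_1$ is the half-spin module with weights $\frac12(\pm1,\dots,\pm1)$
having an even number of minus signs. We have $\sum z_i=128$ and
$\sum t_i\leq-8$, and every $t_i$ is even. We consult \eqref{eq:listE8}, and use
that $\dim\lie l_i=2z_i+t_i$.

Suppose no trace equals $-6$. Traces $(-4,-2,-2)$ do not give $\sum z_i=128$.
Traces $(-4,-4,\leq0)$ give $z_3\in\{32,44,56\}$ and $t_3=0$. The only solution is
$(D_7,D_7,A_7)$, which Lemma~\ref{lem:D7D7A7} excludes.

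So we may assume $t_1=-6$. Then $A_1$ is a positive multiple of an odd root,
$z_2+z_3=58$, and $t_2+t_3\leq-2$. Assume $t_2<0$. If $\lie l_2$ is $D_6$,
$D_5A_2$ or $D_4A_2$, then $\dim\lie l_3$ is $44$, $46$, $60$ or $76$, and no such
Levi subalgebra exists. Four possibilities remain:
\[
\begin{array}{ll}
\text{(a) }\lie l_2=D_7,\ z_3=10;&\text{(b) }\lie l_2=E_6A_1,\ z_3=16;\\[2pt]
\text{(c) }(\lie l_2,\lie l_3)=(D_5A_1,A_7);\qquad&
\text{(d) }(\lie l_2,\lie l_3)=(D_4A_1,E_6).
\end{array}
\]

\subsection{}
We exclude (c) and (d) by the PRV theorem. Let
$X_0=\prod_iG_0/(G_0\cap P_i)\subset X$, which is fixed pointwise by $s$. By
Proposition~\ref{prop:red}(2), the map $G\times X_0\to X$ is dominant. For a line
bundle on $X$ of weight $L'$, let $\psi(L')$ be the scalar by which $s$ acts on
its restriction to $X_0$. Then $\psi$ is multiplicative, and $\psi(L')=1$ whenever
$c(L')\neq0$. Since $A_1$ is a multiple of an odd root, $\psi(\theta,0,0)=-1$,
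where $\theta$ is the highest root.

The \emph{support} of $A_i$ is the set of nodes at which its dominant conjugate is
nonzero. Suppose that $j$ lies in the support of one of $A_2,A_3$, that $j'$ lies
in the support of the other, and that
\begin{equation}\label{eq:oddroot}
 \Lambda_{j'}=\overline{\Lambda_j+\beta}\quad\text{for a root }\beta\text{ with }
 k:=\langle\Lambda_j,\beta^\vee\rangle\text{ odd.}
\end{equation}
Reflecting in $\beta$ gives $\Lambda_{j'}=\overline{\Lambda_j-(k+1)\beta}$. By the
PRV theorem, $c(a\theta,\Lambda_j,\Lambda_{j'})\neq0$ both for $a=1$ and for the
even number $a=|k+1|$. This contradicts $\psi(\theta,0,0)=-1$.

Condition \eqref{eq:oddroot} holds for $j=j'$, with $\beta=-\alpha_j$. It also
holds for $(j,j')=(2,1)$ and $(2,6)$. Indeed $\Lambda_2$ is conjugate to
$(2,1,1,1,1,0,0,0)$. Adding the root $(-1,-1,0^6)$, for which $k=-3$, gives a
conjugate of $\Lambda_1$. Adding the root $(0,1,0,0,0,1,0,0)$, for which $k=1$,
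gives a conjugate of $\Lambda_6$.

In case (c), the support of $A_3$ is $\{2\}$, and that of $A_2$ is $\{6,8\}$,
$\{6,7\}$ or $\{1,7\}$. In case (d), the support of $A_3$ is $\{7,8\}$, and that
of $A_2$ contains $7$ or $8$. So both cases are impossible.

\subsection{}
For (a) and (b), let $\lambda,\mu,\nu$ be the $D_8$-dominant conjugates of
$A_1,A_2,A_3$. Then $\lambda=a(\frac12,\dots,\frac12)$ with $a>0$. The weight $\mu$
is a multiple of a lattice vector of norm $4$ in case (a), and of norm $6$ in case
(b). The value of $\dim\lie l_{2,0}$, namely $44$ or $40$, determines it:
\[
 \text{(a) }\mu=b(1,1,1,1,0,0,0,0),\qquad
 \text{(b) }\mu=b(\tfrac32,\tfrac32,\tfrac12,\tfrac12,\tfrac12,\tfrac12,\tfrac12,\tfrac12),
 \qquad b>0 .
\]

Since $\cH^0(\lie g_0)=0$, the $A_i$ lie in no proper parabolic subalgebra of
$\lie g_0$. So the inequality of Lemma~\ref{lem:scott}(1) is strict when $u$ is an
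isotropic vector of $\CC^{16}$ or a pure spinor. Refine the three filtrations of
$\CC^{16}$ to complete isotropic flags $F_\bullet$, $M_\bullet$, $E_\bullet$,
indexed by dimension. Let $E_8^-$ be the maximal isotropic subspace containing
$E_7$ and different from $E_8$.

In case (a), the isotropic spaces $F_8\cap M_4^\perp\cap E_3^\perp$ and
$M_4^\perp\cap E_5$ are nonzero by a dimension count. They give
$\frac a2-\nu_4<0$ and $-\frac a2+\nu_5<0$. Hence
\begin{equation}\label{eq:linea}
 \nu_4>\nu_5\qquad\text{in case (a).}
\end{equation}
In case (b), the space $F_8\cap M_2^\perp\cap E_5^\perp$ is nonzero by a dimension
count. The space $M_8\cap E_8^-$ is nonzero because the two subspaces belong to
opposite families. They give $\frac a2-\frac b2-\nu_6<0$ and
$-\frac a2+\frac b2-\nu_8<0$. Hence
\begin{equation}\label{eq:lineb}
 \nu_6+\nu_8>0\qquad\text{in case (b).}
\end{equation}

We index the weights of $\lie g_1$ by strict partitions $\kappa$ with parts at most
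$7$: a plus sign in position $j\leq7$ corresponds to a part $8-j$. Write
$\nu[\kappa]$ for the value of $\nu$ on this weight. It is weakly increasing under
containment of partitions, and $\nu[\kappa^\vee]=-\nu[\kappa]$, where
$\kappa^\vee$ is the complement of $\kappa$ in $\{1,\dots,7\}$. There are eight
partitions of the middle size $14$. The Schubert classes of the variety of pure
spinors multiply as the Schur functions $P_\kappa$ \cite{Pra}.

We have $\lambda[321]=0$ and $\mu[\sigma]=0$, where $\sigma=54$ in case (a) and
$\sigma=621$ in case (b). If $P_\kappa$ occurs in $P_{321}P_\sigma$, the Schubert
varieties of types $321$, $\sigma$, $\kappa^\vee$ for the three flags have a
common point. Strictness in Lemma~\ref{lem:scott}(1) then gives
$\nu[\kappa^\vee]<0$.

The coefficient of $P_\kappa$ in $P_{321}P_\sigma$ is that of $Q_{321}$ in
$Q_{\kappa/\sigma}$, and the latter function is the product of the functions of the
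connected components of the shape. A component which is an ordinary Young diagram
$\eta$ contains $Q_\zeta$ whenever $s_\eta$ occurs in $P_\zeta$ \cite{Ste}. Recall
that $P_3$ and $P_{21}$ contain $s_{21}$, that $P_{31}$ contains $s_{22}$, that
$P_{32}=s_{32}+s_{311}+s_{221}$, and that $P_{321}=s_{321}$. By the Pieri rule,
$Q_{321}$ occurs in each of $Q_1Q_{32}$, $Q_2Q_{31}$ and $Q_3Q_{21}$. The last two
rows of the following table show a product occurring in $Q_{\kappa/\sigma}$.
\[
\begin{array}{c|ccccccc}
\kappa&762&753&7521&7431&6531&6432&54321\\
\kappa^\vee&5431&6421&643&652&742&751&76\\ \hline
\sigma=54&Q_2Q_{31}&Q_3Q_{21}&Q_3Q_{21}&Q_2Q_{31}&Q_2Q_{31}&Q_1Q_{32}&Q_{321}\\
\sigma=621&&Q_1Q_{32}&Q_1Q_{32}&Q_1Q_{32}&Q_{321}&&
\end{array}
\]

In case (a), $\nu$ is negative on all seven partitions in the second row. Every
partition of size at most $13$ other than $7321$ is contained in one of them. So
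$\nu$ can vanish only on $7321$, on its complement, and on the eight partitions of
size $14$. Since $z_3=10$, it vanishes on all of these. Then
$\nu_4-\nu_5=\nu[7421]-\nu[7321]=0$, contradicting \eqref{eq:linea}.

In case (b), $\nu$ is negative on $6421$, $643$, $652$ and $742$. The partitions of
size at most $13$ contained in none of these are
\[
 75,\quad76,\quad751,\quad7321,\quad5431 .
\]
Suppose that $\nu$ vanishes on $r$ of these five and on $r'$ partitions of size
$14$, so that $z_3=2r+r'$. By \eqref{eq:lineb}, $\nu[762]>\nu[76]$ and
$\nu[752]>\nu[75]$. Since $762=5431^\vee$, the first inequality shows that $\nu$
does not vanish on both $76$ and $5431$. So $r\leq4$. If $r=4$, then $\nu[75]=0$.
The second inequality then shows that $\nu$ is nonzero on $752$ and on its
complement, so $r'\leq6$. In all cases $z_3\leq14$, whereas $z_3=16$.

All ten cases are impossible. This proves Theorem~\ref{thm:conn}, and with it
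Theorem~\ref{thm:sat}. \qed

\begin{thebibliography}{KKM}

\bibitem[BK]{BK1} P.~Belkale and S.~Kumar, \emph{Eigenvalue problem and a new product in cohomology of flag varieties}, Invent. Math. 166 (2006).

\bibitem[BS]{BS} A.~Berenstein and R.~Sjamaar, \emph{Coadjoint orbits, moment polytopes, and the Hilbert--Mumford criterion}, J. Amer. Math. Soc. 13 (2000).

\bibitem[BZ]{BZ} A.~Berenstein and A.~Zelevinsky, \emph{Tensor product multiplicities, canonical bases and totally positive varieties}, Invent. Math. 143 (2001).

\bibitem[CB]{CB} W.~Crawley-Boevey, \emph{On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero}, Duke Math. J. 118 (2003).

\bibitem[DN]{DN} J.-M.~Dr\'ezet and M.~S.~Narasimhan, \emph{Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent. Math. 97 (1989).

\bibitem[GRV]{GRV} M.~Gupta, K.~N.~Raghavan and S.~Viswanath, \emph{Kostant--Kumar modules: presentation and multiplicities}, arXiv:2608.14098.

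\bibitem[Kac]{Kac} V.~G.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem[KKM]{KKM} M.~Kapovich, S.~Kumar and J.~J.~Millson, \emph{The eigencone and saturation for Spin(8)}, Pure Appl. Math. Q. 5 (2009).

\bibitem[KM1]{KM1} M.~Kapovich and J.~J.~Millson, \emph{Structure of the tensor product semigroup}, Asian J. Math. 10 (2006).

\bibitem[KM2]{KM2} M.~Kapovich and J.~J.~Millson, \emph{A path model for geodesics in Euclidean buildings and its applications to representation theory}, Groups Geom. Dyn. 2 (2008).

\bibitem[Kie]{Kie} J.~Kiers, \emph{On the saturation conjecture for Spin$(2n)$}, Exp. Math. 30 (2021).

\bibitem[KT]{KT} A.~Knutson and T.~Tao, \emph{The honeycomb model of $GL_n(\CC)$ tensor products I: proof of the saturation conjecture}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Ku1]{Kum1} S.~Kumar, \emph{Proof of the Parthasarathy--Ranga Rao--Varadarajan conjecture}, Invent. Math. 93 (1988).

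\bibitem[Ku2]{Kum2} S.~Kumar, \emph{Descent of line bundles to GIT quotients of flag varieties by maximal torus}, Transform. Groups 13 (2008).

\bibitem[Lu1]{Lun1} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[Lu2]{Lun2} D.~Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).

\bibitem[Mat]{Mat} O.~Mathieu, \emph{Construction d'un groupe de Kac--Moody et applications}, Compositio Math. 69 (1989).

\bibitem[MFK]{MFK} D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.

\bibitem[OAI]{OAI} OpenAI, \emph{Tensor saturation for even spin groups}, preprint (2026), github.com/openai/math.

\bibitem[Pra]{Pra} P.~Pragacz, \emph{Algebro-geometric applications of Schur $S$- and $Q$-polynomials}, Lecture Notes in Math. 1478, Springer, 1991.

\bibitem[Sco]{Sco} L.~L.~Scott, \emph{Matrices and cohomology}, Ann. of Math. 105 (1977).

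\bibitem[Ste]{Ste} J.~R.~Stembridge, \emph{Shifted tableaux and the projective representations of symmetric groups}, Adv. Math. 74 (1989).

\bibitem[Vin]{Vin} \`E.~B.~Vinberg, \emph{The Weyl group of a graded Lie algebra}, Math. USSR-Izv. 10 (1976).

\end{thebibliography}

\end{document}
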